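\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
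\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Stable moduli spaces of Weinstein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a Madsen--Weiss theorem for Weinstein domains of every dimension $2n\geq 4$, and apply it to the symplectomorphism groups of complete intersections.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n \geq 2$, and let $W$ be a compact $2n$-manifold. Following Cieliebak \cite{Cie}, a \emph{Weinstein structure} on $W$ is a pair $(\lambda,\phi)$ in which $d\lambda$ is symplectic, $\phi$ has $\partial W$ as its regular maximal level set, and the Liouville vector field $Z$ satisfies $d\phi=g(Z,-)$ for some positive, not necessarily symmetric, tensor $g$. No Morse condition is imposed, since none survives in general families. Weinstein cobordisms are defined in the same way.

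Fix a fibration $\theta: B\to B\U(n)$, with $B$ path-connected and having countable homotopy groups. A \emph{$\theta$-structure} is a lift along $\theta$ of the map classifying the complex tangent bundle. We write $\cM^\theta(W)$ for the path component of $W$ in the space classifying smooth bundles of Weinstein $\theta$-domains whose boundary is identified with $\partial W$ as a contact $\theta$-manifold. When $\theta$ is the identity, this is a component of the homotopy quotient by $\Diff_\partial(W)$ of the space of Weinstein structures inducing the given contact structure. The Pontrjagin--Thom construction, translated into the base point component, gives a map
$$\alpha:\cM^\theta(W)\lra\Omega^\infty_0MT\theta,$$
where $MT\theta$ is the Thom spectrum of $-\theta^*\gamma_n$. For $n=1$ and $\theta$ the identity the source would be a moduli space of Riemann surfaces, and Madsen and Weiss \cite{MW} proved that $\alpha$ is a homology isomorphism in the limit of large genus. Our aim is to prove the same in all dimensions.

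The role of large genus is played by the following notion. Let $W_0\subset W_1\subset\cdots$ be Weinstein $\theta$-domains, each a sublevel set in the next. Call the sequence \emph{universal} if for every Weinstein $\theta$-cobordism $C$ starting at some $\partial W_i$ there are an $i'$ and a further cobordism $C'$ such that $C\cup C'$ is homotopic to $W_{i'}\setminus\mathrm{int}(W_i)$ relative to the boundary.

\begin{MainThm}\label{thm:A}
Every Weinstein $\theta$-domain of dimension $2n\geq4$ is the first term of a universal sequence. For any universal sequence the map
$$\alpha_*:\colim_{i\to\infty}H_*(\cM^\theta(W_i);\bZ)\lra H_*(\Omega^\infty_0MT\theta;\bZ)$$
is an isomorphism.
\end{MainThm}

So the rigidity of Weinstein domains leaves no trace in their stable characteristic classes. For example, when $\theta$ is the identity the stable rational cohomology is the polynomial ring on the classes $\kappa_c=\pi_!\,c(T_v)$, where $c$ ranges over the monomials in $c_1,\ldots,c_n$ of degree $>2n$.

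Our starting point was the work of Randal-Williams \cite{RW}, who determines the diffeomorphisms of a hypersurface in $\mathbb{CP}^4$ that arise by monodromy, and asks whether symplectomorphisms give anything more. On the smooth side he can compute with Thom spectra, by \cite{GRW2}. Theorem \ref{thm:A} provides such a tool on the symplectic side, and we use it to answer the analogous question about higher homology for complete intersections.

Let $\theta_n:B\U(n)\langle n\rangle\to B\U(n)$ be the $n$-connected cover. Then $H^*(\Omega_0^\infty MT\theta_n;\bQ)$ is the polynomial ring $\bQ[\kappa_c]$, where now $c$ ranges over the monomials of degree $>2n$ in the $c_i$ with $n/2<i\leq n$. Let $X\subset\mathbb{CP}^{n+r}$ be a smooth $n$-dimensional complete intersection with the Fubini--Study form, and let $V\subset X$ be the complement of a transverse hyperplane section. It is stably framed by its defining equations, so has a $\theta_n$-structure.

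\begin{MainThm}\label{thm:B}
Fix $n\geq2$, $r>n/2$ and $k\geq0$. If the degrees of the equations defining $X$ are all large enough, then in degrees $*\leq k$:
\begin{enumerate}[(i)]
\item the map $H_*(B\Symp_c(V);\bZ)\to H_*(\Omega^\infty_0MT\theta_n;\bZ)$ is split surjective;
\item the map $\bQ[\kappa_c]\to H^*(B\Symp(X);\bQ)$ is injective.
\end{enumerate}
\end{MainThm}

All of these $\kappa_c$ vanish on the universal algebraic family (Remark \ref{rem:Alg}). Thus, already for threefolds in $\mathbb{CP}^5$, symplectic bundles with fibre $X$ are far more plentiful than algebraic ones.

\begin{remark}
Three things are not proved here. We give no range in which $H_*(\cM^\theta(W_i))$ is stable. We do not show that the map in Theorem \ref{thm:B} (i) is injective in the limit, which would seem to need a comparison of Weinstein with Liouville families. And Theorem \ref{thm:B} does not cover hypersurfaces, because we use the embedding theorem for Stein manifolds.
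\end{remark}

The model for Theorem \ref{thm:A} is the work of Galatius and Randal-Williams on smooth manifolds \cite{GRW1,GRW2}, from which we take universal ends, resolutions by the cores of handles, and downward induction on the index. The closest symplectic result is Lazarev's theorem \cite[Theorem 1.1]{Laz} that any two Weinstein cobordisms out of the same contact manifold become homotopic when suitably extended; our Proposition \ref{prop:Res} is a version of it with parameters. Ayala \cite{Aya} has considered a cobordism category of contact manifolds and strong symplectic cobordisms. Ebert \cite{Eb} proved independence of $\kappa$-classes for holomorphic bundles whose fibre is allowed to vary. To our recollection Eliashberg and Galatius have informally raised the possibility of a theorem like Theorem \ref{thm:A}, but we know of no written account.

\vspace{2ex}

\noindent\textbf{Strategy.} We form a category $\cC$ of contact manifolds and Weinstein cobordisms, and prove one flexibility statement and one stability statement about it.

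The first, in Section \ref{sec:Flex}, is that $B\cC\simeq\Omega^{\infty-1}MT\theta$. The space $B\cC$ only sees the germ of a Weinstein structure along one level set, and a tight level can be made overtwisted by moving it past a critical point. This lets us apply the theorem of Borman, Eliashberg and Murphy \cite{BEM} at regular points. Critical points are treated by delooping once more, in the spirit of \cite{Kup}.

The second, in Section \ref{sec:Stab}, is that attaching a handle at the \emph{incoming} end of a cobordism does not change stable homology. A generic isotropic sphere flows all the way through a Weinstein cobordism, and can be capped off at the far end. This gives a resolution, and from it surjectivity. Injectivity comes from the fact that two parallel critical handles have Legendrian isotopic belt spheres.

Theorem \ref{thm:A} then follows by group completion, and Theorem \ref{thm:B} is deduced in Section \ref{sec:CI}.

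\section{Some recollections}

\subsection{Families}

All of our spaces are realisations of sheaves on smooth manifolds, whose value on $T$ is a set of smooth families over $T$. We follow \cite[\S2]{MW} and \cite[\S2]{GMTW}, and suppress both the realisation and the auxiliary embeddings into $T\times\bR^\infty$.

We use three facts from these sources. An element of a relative homotopy group is represented by a family over $\bR^q$ with a lift outside a ball, and it vanishes if the lift extends everywhere after a concordance of such data. A map along which concordances lift may be treated as a fibration. Finally, the classifying space of a sheaf of categories $\cP$ is equivalent to the sheaf $\beta\cP$ of \emph{cocycles} \cite[Theorem 4.1.2]{MW}. A cocycle over $T$ is a locally finite open cover, with objects over all finite intersections and compatible morphisms between their restrictions.

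Germs of functions with a non-isolated critical point have infinite codimension \cite{Tou}. By transversality we may therefore assume, whenever it is convenient, that functions have isolated critical points in every fibre. This does not change the homotopy type of any of our sheaves.

\subsection{Pseudoconvex pairs}\label{sec:Psc}

Let $J$ be an almost complex structure on $W$ and $\phi$ a function. Put $\lambda=-d\phi\circ J$ and $\xi=\ker d\phi\cap\ker\lambda$. We call $(J,\phi)$ \emph{pseudoconvex} if
$$d\lambda(v,Jv)>0\quad\text{for all }0\neq v\in\xi.$$
This is an open condition, and is preserved by increasing reparametrisations of $\phi$. At a regular point it says that $\lambda$ is a contact form on the level set and that $d\lambda$ tames $J|_\xi$; this involves only $J$ along that level. At a critical point with Hessian $H$ it says that $H(v,v)+H(Jv,Jv)>0$ for $v\neq0$, and then $(\lambda,\phi)$ is Weinstein nearby.

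Away from the critical points, the kernel of $d\lambda|_{\ker\lambda}$ is a line field transverse to the levels. Let $Z$ be a vector field spanning it, with $d\phi(Z)>0$, and equal to the Liouville field near the critical points. Its flow preserves $\ker\lambda$, so acts between levels by contactomorphisms. At a critical point the eigenvalues of the linearisation of $Z$ are symmetric under $\mu\mapsto1-\mu$. A nondegenerate critical point is a hyperbolic zero of $Z$ of index $\leq n$, and $\lambda$ vanishes on its stable manifold \cite[Proposition 11.9]{CE}.

\begin{lemma}\label{lem:J}
Let $\lambda$ be a $1$-form which is contact on the regular part of each level of $\phi$. Suppose that a pseudoconvex $J$ with $\lambda=-d\phi\circ J$ is given near a closed set containing the critical points. Then its extensions to $W$ form a contractible space.
\end{lemma}
\begin{proof}
At a regular point the equation says that $J$ preserves $\xi$ and induces a prescribed complex structure on $TW/\xi$. Such a $J$ consists of a complex structure on $\xi$, which must be tamed by $d\lambda$, and an off-diagonal term lying in an affine space. So we are extending a section of a bundle with contractible fibres.
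\end{proof}

We may therefore freely multiply $\lambda$ by a positive function equal to $1$ near the critical points. We may also replace $\phi$ by any \emph{admissible} function $\psi$, meaning that $\psi-\phi$ is locally constant near the critical points and $d\psi(Z)>0$ away from them. Both are convex choices. Along any deformation of $J$ we carry $\theta$-structures by homotopy lifting.

\begin{lemma}\label{lem:Model}
On a compact cobordism with given contact structures on its boundary, the spaces of pseudoconvex pairs and of Weinstein structures are naturally weakly equivalent, compatibly with the complex tangent bundles.
\end{lemma}
\begin{proof}
Let $\cP$ be the space of those $(\lambda,\phi)$ which are Weinstein near the critical set and contact on the regular part of each level. Multiplying $\lambda$ by $e^{C\phi}$ with $C\geq0$ preserves $\cP$ and its subspace of Weinstein structures, and for large $C$ moves any compact family into this subspace. So it remains to compare pseudoconvex pairs with $\cP$. By Lemma \ref{lem:J} it suffices to deform a compact family in $\cP$ until it comes from a pseudoconvex $J$ near the critical set, keeping it fixed wherever such a $J$ is already given.

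Near the critical set write $\lambda=-d\phi\circ A$, with $A$ an endomorphism tamed by $d\lambda$, meaning $d\lambda(v,Av)>0$ for $v\neq0$. Such $A$ correspond to the tensors $g$, so we can take $A=J$ where $J$ is given. At a critical point $d\lambda$ equals
$$\omega_A(u,v)=H(v,Au)-H(u,Av).$$
As $A$ has no real eigenvalues, we can apply real M\"obius transformations to it. By checking the generators $A+c$, $cA$ (with $c>0$) and $-A^{-1}$, one finds that a form taming $A$ tames all its transforms, and that $\omega_{A'}$ tames $A'$ for each transform $A'$. Since $\omega_A$ is linear in $A$, it follows that $\omega_{A'}$ tames $A'$ for every $A'$ in the convex hull of the transforms.

Let $J(A)$ be the average of the transforms of $A$ by $\mathrm{SO}(2)$. The corresponding average of any point of the upper half plane is $i$. So $J(A)^2=-1$, and $J(A)=A$ if $A^2=-1$. Put $A_s=(1-s\sigma)A+s\sigma J(A)$, where $\sigma$ is $1$ near the critical set, is supported where $|d\phi|$ is small, and is so slowly varying a function of $\log|d\phi|$ that $|d\sigma||d\phi|$ is small. Then $-d(d\phi\circ A_s)$ tames $A_s$ on the support of $\sigma$, and $\lambda_s=-d\phi\circ A_s$ is the required deformation.
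\end{proof}

\subsection{Cobordism categories}

An object of $\Cob$ is a closed $(2n-1)$-manifold $Y$ with a complex structure and a $\theta$-structure on $TY\oplus\bR$. A morphism is a compact cobordism with an almost complex structure $J$, a $\theta$-structure, and a function $\phi$ to an interval $[0,a]$, all cylindrical near the boundary $\phi^{-1}\{0,a\}$. By \cite{GMTW} we have $B\Cob\simeq\Omega^{\infty-1}MT\theta$, and the map from $\Cob(\emptyset,Y)$ to paths in $B\Cob$ is the Pontrjagin--Thom map.

Let $\cC\subset\Cob$ be the subcategory in which $(J,\phi)$ is pseudoconvex. We write $C\cup C'$ for $C$ followed by $C'$. By Lemma \ref{lem:Model}, $\cM^\theta(W)$ is a path component of $\cC(\emptyset,\partial W)$. Because pseudoconvexity is a condition on each regular level separately, a path of objects defines a morphism without critical points, which we call a \emph{cylinder}. Cylinders are invertible up to homotopy, and inserting them shows that the source--target map of $\cC$ is a fibration.

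Let $\cG(T)$ consist of the submersions $E\to T$ with $2n$-dimensional fibres, having a fibrewise $J$ and $\theta$-structure and a function $\phi:E\to\bR$ whose zero level $N$ is proper over $T$. These are considered only as germs along $N$. Let $\cG^c\subset\cG$ be the subsheaf of pseudoconvex germs.

\begin{lemma}\label{lem:Germs}
There are compatible weak equivalences $B\Cob\simeq\cG$ and $B\cC\simeq\cG^c$.
\end{lemma}
\begin{proof}
The first is proved in \cite[\S4]{GMTW} with families proper over $T\times\bR$ in place of germs. Restricting to $\phi^{-1}(-\varepsilon,\varepsilon)$ and rescaling identifies the two. That proof uses three operations: choosing regular values locally in $T$, stretching the structure near a regular level until it is cylindrical, and rescaling $\phi$. All three preserve pseudoconvexity.
\end{proof}

We use the group completion theorem in the following form; see \cite[\S7]{GMTW} and \cite[\S6]{ERW}.

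\begin{theorem}\label{thm:GC}
Let $\cA$ be a category whose source--target map is a fibration, let $K_0\to K_1\to\cdots$ be morphisms, and put $F(Y)=\hocolim_i\cA(Y,K_i)$. If every morphism induces a homology (respectively, weak) equivalence on $F$, then the map from $F(Y)$ to the space of paths from $Y$ to $K_0$ in $B\cA$ is a homology (respectively, weak) equivalence.
\end{theorem}

\section{Flexibility: overtwisted discs and the cobordism category}\label{sec:Flex}

In this section we prove the following.

\begin{theorem}\label{thm:Cob}
The map $B\cC\to B\Cob\simeq\Omega^{\infty-1}MT\theta$ is a weak equivalence.
\end{theorem}

Let $\cG^h\subset\cG$ consist of the germs which are pseudoconvex at their fibrewise critical points. By Lemma \ref{lem:Germs} it is enough to show that both inclusions $\cG^c\subset\cG^h\subset\cG$ are weak equivalences. These are Propositions \ref{prop:Reg} and \ref{prop:Crit}.

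\subsection{Regular points}

We use \cite[Theorem 1.2]{BEM}, which says the following. On a connected manifold of dimension $2n-1$, fix a contact germ near the boundary and an overtwisted disc in the interior. Then the contact structures extending these data form a weakly equivalent subspace of the almost contact structures extending them. We need a variant in which the manifold is allowed to change with the parameter.

\begin{lemma}\label{lem:BEM}
Let $U\to\bR^q$ be a submersion with $(2n-1)$-dimensional fibres, having a fibrewise almost contact structure which is contact outside a compact set $K$. Let $\cD_0,\ldots,\cD_q\subset U\setminus K$ be disjoint, each a finite disjoint union of families of overtwisted discs over closed balls in $\bR^q$. Suppose that every component of a fibre which meets $K$ contains, for each $j$, a disc of $\cD_j$ lying over an interior point of its ball. Then the structure is homotopic, with compact support, to a fibrewise contact one.
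\end{lemma}
\begin{proof}
Replace $U$ by the open subset formed by the components of fibres that contain such discs. We construct compact sets $K=K_0\subset K_1\subset\cdots$, with $K_j$ disjoint from $\cD_j,\ldots,\cD_q$. Given $K_j$, choose in each fibre a compact codimension $0$ submanifold $M$ which contains that fibre of $K_j$ in its interior, misses $\cD_{j+1},\ldots,\cD_q$, and has one of the above discs of $\cD_j$ inside each component. It thickens to a product with the same properties over a small ball. Finitely many of these products cover $K_j$, and we let $K_{j+1}$ be their union.

Triangulate $\bR^q$ so finely that, for every $j$, each simplex meeting the image of $K_j$ lies in one of the balls chosen for $K_j$. Suppose that we have changed the structure only inside $K_j$, and made it contact over a neighbourhood of the $(j-1)$-skeleton. Over a $j$-simplex it is contact near $\partial M$ and near the chosen discs, where Gray stability lets us assume that it is constant. The cited theorem makes it contact over the simplex, relative to the boundary of the simplex. As the contact condition is open, this extends to a homotopy supported in $K_{j+1}$ which makes it contact over a neighbourhood of the $j$-skeleton.
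\end{proof}

\begin{proposition}\label{prop:Reg}
The inclusion $\cG^c\subset\cG^h$ is a weak equivalence.
\end{proposition}
\begin{proof}
Contact $(+1)$-surgery on a loose Legendrian sphere is overtwisted for $n\geq3$ \cite[Theorem 1.1]{CMP}, as is $(+1)$-surgery on a stabilised knot for $n=2$ \cite{Oz}. Such spheres exist in a Darboux ball with trivial rotation class \cite{Mur}. Attach handles below a Darboux ball along $q+1$ of them, lying in disjoint smaller balls. This gives a pseudoconvex cobordism $\Gamma$ which is a product along its sides, whose top is the Darboux ball, and whose bottom contains $q+1$ disjoint overtwisted discs. The rotation classes being trivial, a constant $\theta$-structure on the top and sides extends over $\Gamma$. As $n\geq2$, the regular part of each level of $\Gamma$ is connected.

Take an element of $\cG^h(\bR^q)$ which is pseudoconvex over $|x|\geq\frac12$. Let $U$ be the set of regular points of $N$ over the open unit ball. The points at which pseudoconvexity fails form a compact set $K\subset U$; let $K'$ be a compact neighbourhood of it. Choose a function on $U$ with fibrewise isolated critical points. Every component of a fibre contains a regular point of this function. By compactness there are therefore finitely many local sections over closed balls, lying in distinct level sets of the function and so disjoint, such that each component meeting $K'$ meets one of them over an interior point.

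Pseudoconvexity along a section only constrains the first derivatives of $J$ there, so we can achieve it by a deformation supported in $K'$. By Darboux's theorem and Lemma \ref{lem:J}, we can then arrange that near each section the structure is the constant standard one. There we replace the zero level by a level of $\Gamma$, at a depth given by a cut-off function on $\bR^q$, which reaches the bottom of $\Gamma$ over a slightly smaller ball. Scaling the cut-off function shows that this is a concordance in $\cG^h$, and all the new points are pseudoconvex.

Now Lemma \ref{lem:BEM} applies to the regular part of the new zero level. The homotopy it provides is induced by a deformation of $J$, as in Lemma \ref{lem:J}, and ends in $\cG^c$. Nothing has changed over $|x|\geq1$.
\end{proof}

\subsection{Critical points}

We cut the zero level into pieces, using a second function $t$. Let $\cA$ be the category whose objects are closed $(2n-2)$-manifolds $P$ with a complex structure and a $\theta$-structure on $TP\oplus\bR^2$. A morphism is a germ along a compact zero level, as in $\cG$, with a function $t$ to an interval $[0,a]$. Near $t=0$ and $t=a$ it is a product of an object with the $(t,\phi)$-plane. Let $\cA^h$ be the subcategory with the same objects whose morphisms are pseudoconvex at critical points. Both have fibrant source--target maps, and
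$$\cA(\emptyset,\emptyset)\simeq\cG,\qquad\cA^h(\emptyset,\emptyset)\simeq\cG^h.$$

We use the following description of a family over $\bR^q$ whose zero level $N\subset E$ is cut out transversely. Write $E$ as the germ of $N\times\bR$, with $\phi$ the last coordinate. Let $f:N\to\bR^q$ be the projection, and let $\nu:N\to\bR^q$ be the derivative of $E\to\bR^q$ in the $\phi$-direction. Along $N$ the vertical tangent bundle is
$$T_v=\ker(df\oplus\nu:TN\oplus\bR\to\bR^q).$$
The critical points are those at which $T_v\subset TN$. There $\nu$ spans the cokernel of $df$, and the Hessian of $\phi$ is $-d^2f|_{T_v}/\nu$. So pseudoconvexity at critical points depends only on $(f,\nu,J)$. Any deformation of this triple which keeps $df\oplus\nu$ surjective and $f$ suitably proper comes from a deformation of the family.

\begin{lemma}\label{lem:Open}
The map $B\cA^h\to B\cA$ is a weak equivalence.
\end{lemma}
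\begin{proof}
As in Lemma \ref{lem:Germs}, $B\cA$ is equivalent to the sheaf of germs with a function $t$ making $N\to T\times\bR$ proper, and $B\cA^h$ to the subsheaf of those pseudoconvex at critical points. Here one cuts at values of $t$ along which $(t,\phi)$ is a fibrewise submersion on $N$. These exist locally in $T$ because critical points are isolated.

Take such a family over $\bR^q$, lying in the subsheaf over $|x|\geq\frac12$. Shift and rescale $t$ and $\phi$ so as to zoom in on a regular value of $(t,\phi):E\to\bR^2$. Then there is a piece $N'=N_0\times\bR$ of $N$, with $N_0$ compact and $t$ the second coordinate, which lies over the open unit ball and contains all non-pseudoconvex critical points in its interior.

Choose a complement $Q$ to $T_v$, and regard $J$ as a complex structure on $(TN\oplus\bR)/Q$. Then $(f,\nu,Q,J)$ is a section of a natural bundle over $N'$, with $f$ valued in the open unit ball. It solves the open $\Diff(N')$-invariant relation $\cR$ that $df\oplus\nu$ is injective on $Q$. Pseudoconvexity at critical points defines a smaller open invariant relation $\cR^h$. Subtract $c\,\langle-,-\rangle\,\nu$ from the second derivative of $f$, where $c\geq0$ is a sufficiently large function vanishing near $\partial N'$. This deforms the $2$-jet of our section, through formal solutions of $\cR$, to a formal solution of $\cR^h$.

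Every component of $N'\setminus\partial N'$ has an exit to infinity, so Gromov's parametric $h$-principle for open invariant relations holds relative to $\partial N'$ \cite[\S7.2]{EM}. For $\cR^h$ it gives a genuine solution. For $\cR$ it joins this to the original section through genuine solutions. Properness is preserved because $N_0$ is compact.
\end{proof}

\begin{lemma}\label{lem:Groupoid}
In both $\cA^h$ and $\cA$ every morphism is invertible up to homotopy.
\end{lemma}
\begin{proof}
By shifting $\phi$ slightly, every morphism is homotopic to one without critical points, which is simply a $(2n-1)$-dimensional $\theta$-cobordism $M$. Rotating $M$ through a half-turn in the $(t,\phi)$-plane gives a morphism $\overline M$ in the opposite direction, once the rotated structures at its ends are corrected by cylinders. The trace $M\times[0,\pi]$ of the rotation is a $\theta$-bordism, relative to the boundary, from $M\cup\overline M$ to a cylinder. Rotating the other way gives an inverse on the other side in the same sense. It is therefore enough to show that $\theta$-bordant morphisms without critical points are homotopic in $\cA^h$.

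Let $N$ be a bordism and $f:N\to[0,1]$ a Morse function on it. Any function $\nu$ which vanishes near the boundary and makes $(df,\nu)$ nowhere zero defines a family over $[0,1]$, as above. If $\nu\leq0$ then $T_v\cong TN$, so the family has a $\theta$-structure. The same then holds for any $(df',\nu')$ which is homotopic to this one, relative to the boundary, as a nowhere zero section of $T^*N\oplus\bR$. On each component of $N$ the obstruction to such a homotopy is an integer. Suitably normalised, it changes by $(-1)^i$ when $\nu$ is changed from negative to positive at a critical point of $f$ of index $i$.

Make this change at all critical points of index $>n$, so that every Hessian $-d^2f/\nu$ has index $\leq n$. To cancel the obstruction we have two moves. We can create critical points of indices $n-1$ and $n$ where $\nu<0$, or of indices $n$ and $n+1$ where $\nu>0$, and in either case reverse the sign of $\nu$ at the one of index $n$. These moves change the obstruction by $(-1)^n$ and $-(-1)^n$, and keep all Hessians of index $\leq n$. Finally, a nondegenerate form of index $\leq n$ is pseudoconvex for some complex structure of either orientation. So we can deform $J$ near the critical points to obtain a path in $\cA^h$.
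\end{proof}

\begin{proposition}\label{prop:Crit}
The inclusion $\cG^h\subset\cG$ is a weak equivalence.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:Groupoid} and Theorem \ref{thm:GC}, with all $K_i=\emptyset$, this inclusion is identified with $\Omega B\cA^h\to\Omega B\cA$. Now apply Lemma \ref{lem:Open}.
\end{proof}

\section{Stability: handles and their twins}\label{sec:Stab}

Let $W_0\subset W_1\subset\cdots$ be a universal sequence, write $K_i=\partial W_i$, and put
$$F(Y)=\hocolim_{i\to\infty}\cC(Y,K_i).$$
This section shows that universal sequences exist, and proves the following.

\begin{theorem}\label{thm:Stab}
Every morphism $Y\to Y'$ of $\cC$ induces an isomorphism $H_*(F(Y'))\to H_*(F(Y))$.
\end{theorem}

\subsection{Handles}

A \emph{handle} on $Y$ is a morphism out of $Y$ with a single critical point, which is nondegenerate. By perturbing $\phi$ and stretching at regular levels, every morphism is homotopic to a composite of handles and cylinders.

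In any morphism out of $Y$, call a nondegenerate critical point \emph{free} if its stable manifold is a compact disc with boundary in $Y$. This is an open condition. The disc is its \emph{core}, and the boundary is its \emph{attaching sphere}, which is isotropic. Given a finite set $S$ and open sets $O_s\subset Y$ for $s\in S$, define:
\begin{enumerate}[(i)]
\item $\cM_S(K)$, the sheaf of morphisms $Y\to K$ with distinct free critical points $x_s$ marked, the attaching sphere of $x_s$ lying in $O_s$;
\item $\cE_S$, the sheaf of such morphisms with arbitrary target and no other critical points;
\item $\cH_S$, the sheaf of germs of such morphisms along the union of the cores.
\end{enumerate}

\begin{lemma}\label{lem:Cut}
The restriction $\cE_S\to\cH_S$ is a weak equivalence. If $h_S:Y\to Y_S$ lies in $\cE_S$, then composition with $h_S$ identifies $\cC(Y_S,K)$ with the homotopy fibre of $\cM_S(K)\to\cH_S$ over its germ.
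\end{lemma}
\begin{proof}
We first lower a free critical point $x$ below any given $\delta>0$, by an admissible change of $\phi$ supported near its core. Near the core choose a function $\rho\geq0$ vanishing exactly on it, nondegenerately in the normal directions, with $d\rho(Z)\geq0$ near $x$. This is possible as $x$ is hyperbolic. Since $Z$ is tangent to the core, $|d\rho(Z)|$ is bounded by a multiple of $\rho$. So after multiplying $\rho$ by $e^{C\phi}$ we have $d\rho(Z)\geq0$ along a whole neighbourhood of the core. Let $\beta$ be a non-increasing cut-off function of $\rho$, equal to $1$ near the core. Let $g$ satisfy $g'>0$ and $g\leq\mathrm{id}$, with $g=\mathrm{id}$ near $0$, $g'=1$ near $\phi(x)$, and $g(\phi(x))<\delta$. Then $\psi=\phi+\beta\cdot(g(\phi)-\phi)$ is admissible.

By openness this can be done locally in any family. So locally we can find an admissible $\psi$ and a $\delta$ such that $\{\psi\leq\delta\}$ is a compact cobordism whose critical points are exactly the marked ones, all in its interior. For a germ, it can be taken to lie in the union of a collar of $Y$ and any given representative. These properties pass to convex combinations of pairs $(\psi,\delta)$, because the sublevel set of a combination lies in the union of the sublevel sets. So such a pair can be chosen globally, extending one given near a closed set.

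After stretching at the level $\delta$, this proves the first claim. It also shows that $\cM_S(K)$ is equivalent to the sheaf of composable pairs consisting of an element of $\cE_S$ and a morphism to $K$. The latter fibres over $\cE_S$, with fibre $\cC(Y_S,K)$.
\end{proof}

From now on we do not distinguish a handle from its germ. Handles with disjoint attaching spheres can be attached simultaneously. For $S'\subset S$, lowering gives a factorisation $h_S\simeq h_{S'}\cup d$. The map of homotopy fibres which forgets the points of $S\setminus S'$ is then composition with $d$.

Handles can also be \emph{transported}. Let $a$ be a handle with attaching sphere $\Sigma\subset Y$, and let $e$ be a contact embedding of a neighbourhood $O$ of $\Sigma$ into an object $Y'$. The flow identifies the complement of the stable and unstable discs of $a$ with $(Y\setminus\Sigma)\times[0,1]$, and identifies $\ker\lambda$ with the pullback of the contact structure. Remove the part lying over $Y\setminus O$, and glue in $(Y'\setminus e(\Sigma))\times[0,1]$ using $e$. Interpolating between the two choices of $\lambda$ and applying Lemma \ref{lem:J} gives a pseudoconvex handle on $Y'$, though not yet a $\theta$-structure on it. The construction works in families, and returns $a$ when $e$ is the inclusion. In particular handles, with their $\theta$-structures, can be carried along contact isotopies. All of this applies equally upside down, with the \emph{belt sphere}, the boundary of the unstable disc, in place of $\Sigma$.

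\begin{lemma}\label{lem:Std}
Let $C>1$. A handle of index $j$ can be deformed, in an arbitrarily small neighbourhood of its critical point, so that near this point $J$ is the standard structure on $\bC^n$ and, up to a constant,
$$\phi=-\sum_{i\leq j}x_i^2+\sum_{i>j}x_i^2+C|y|^2.$$
\end{lemma}
\begin{proof}
In suitable complex linear coordinates the Hessian is $\sum a_ix_i^2+b_iy_i^2$, with $a_i+b_i>0$ and $b_i>0$. So there is a path $(J_\tau,\phi_\tau)$ of pseudoconvex germs, with a nondegenerate critical point at $0$ and fixed critical value, from the given germ to the model. Substitute for $\tau$ a multiple of a cut-off function $\sigma$ of small support with $|z||d\sigma|+|z|^2|d^2\sigma|$ small. Since $\partial_\tau\phi_\tau=O(|z|^2)$, the result is pseudoconvex and has no new critical points.
\end{proof}

If a handle is attached in an open set $O$, then every trajectory from $Y$ which reaches a small enough neighbourhood of the critical point starts in $O$. So after a modification supported in that neighbourhood, all attaching spheres still lie in $O$.

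\subsection{A resolution}

The next lemma is where we use that our cobordisms are Weinstein and not merely Liouville.

\begin{lemma}\label{lem:Cap}
Let $C:Y\to K$ have isolated critical points, and let $a$ be a handle on $Y$ attached in $O$. Then there is a handle $b$ on $K$ whose critical point is free in $C\cup b$, with germ homotopic to $a$ through handles attached in $O$.
\end{lemma}
\begin{proof}
A trajectory which starts in $Y$ and does not reach $K$ converges to a critical point, so eventually lies in its local centre-stable manifold. By the symmetry of the eigenvalues this has dimension $\leq n$. The starting points of such trajectories thus lie in countably many $C^1$ submanifolds of $Y$ of dimension $\leq n-1$. The attaching sphere $\Sigma$ of $a$ also has dimension $\leq n-1$, and $\dim Y=2n-1$. So a generic small contact isotopy supported in $O$ moves $\Sigma$ off them.

The flow now embeds a neighbourhood of $\Sigma$ into $K$, and we let $b$ be the transport of $a$ along this embedding. The germ of $C\cup b$ along its core has the same $\ker\lambda$ as $a$ preceded by a cylinder, and agrees with it near the critical point. By Lemma \ref{lem:J} the two are homotopic. As the part of the core lying in $C$ is a collar, we can choose the $\theta$-structure on $b$ so that the $\theta$-structures are homotopic too.
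\end{proof}

\begin{corollary}\label{cor:Univ}
Every Weinstein $\theta$-domain begins a universal sequence.
\end{corollary}
\begin{proof}
By Lemmas \ref{lem:Cap} and \ref{lem:Cut} we have $C\cup b\simeq a\cup C'$ for some $C'$. By induction on the number of handles, any two morphisms out of an object become homotopic after composing with further morphisms; this is Lazarev's theorem, with $\theta$-structures. Up to homotopy with moving target there are only countably many morphisms out of each object. So we can list all pairs consisting of an index $i$ and a morphism out of $K_i$ by a diagonal enumeration, and choose each $K_m\to K_{m+1}$ to absorb the next pair on the list.
\end{proof}

\begin{proposition}\label{prop:Res}
Let $a_0,a_1,\ldots$ be handles on $Y$, attached in pairwise disjoint open sets $O_0,O_1,\ldots$. For a finite nonempty $S\subset\mathbb N$, let $Y\to Y_S$ be the result of attaching the $a_s$ with $s\in S$. Then
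$$\hocolim_SF(Y_S)\lra F(Y)$$
is a weak equivalence.
\end{proposition}
\begin{proof}
An \emph{$s$-cap} in a family of morphisms $Y\to K$ is a free critical point attached in $O_s$, together with a concordance from its germ to $a_s$ through handles attached in $O_s$. Let $\cR_S(K)$ be the sheaf of morphisms having an $s$-cap for each $s\in S$, at distinct critical points. By Lemma \ref{lem:Cut} it is equivalent to $\cC(Y_S,K)$. The $\cR_S(K)$ form a strict diagram under forgetting caps, and this is the meaning of the homotopy colimit. Together they form a sheaf of posets $\cP(K)$, whose classifying space is $\hocolim_S\cR_S(K)\simeq\beta\cP(K)$.

Take a family in $\cC(Y,K_i)$ over $\bR^q$ with isolated critical points, and a lift to $\beta\cP(K_i)$ outside the unit ball. After restricting to a larger ball, the lift involves only finitely many labels $s$. Choose $q+1$ new labels $s_0,\ldots,s_q$.

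For each point of the closed unit ball and each new label $s$, Lemma \ref{lem:Cap} gives a handle on $K_i$ whose attachment produces an $s$-cap at that point. By openness it produces one over a small convex neighbourhood. Finitely many of these handles suffice to provide caps with all the new labels near every point. After a small perturbation their attaching spheres are disjoint. Attach them all, obtaining $g:K_i\to K'$.

Now cover the closed unit ball by open sets, each small enough to carry caps with all the new labels, and falling into $q+1$ classes of pairwise disjoint sets. The open stars in the barycentric subdivision of a fine triangulation will do. Over each set in the $m$th class choose an $s_m$-cap. Adjoin these sets to the given cocycle, taking over each intersection all the caps that are present. No label occurs twice, so this extends the lift, after composing with $g$.

By universality there is a $g'$ with $g\cup g'$ homotopic to $K_i\to K_{i'}$. Composition on the right preserves caps, so our relative homotopy class vanishes at the stage $i'$.
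\end{proof}

\subsection{Twins}

Fix a degree $k$, and write $M(Y)=H_k(F(Y);\bZ)$. For disjoint handles $a$ and $b$ on $Y$, let $d_a:Y_a\to Y_{ab}$ and $d_b:Y_b\to Y_{ab}$ be the evident morphisms. Call $a$ and $b$ \emph{twins} if
$$d_a^*:M(Y_{ab})\lra M(Y_a)\quad\text{and}\quad d_b^*:M(Y_{ab})\lra M(Y_b)$$
have the same kernel. This depends only on the homotopy class of the disjoint pair.

We shall find a twin of $a$ attached in a given neighbourhood $O$ of its attaching sphere. For this we may first deform $a$ through handles attached in $O$. Indeed, the resulting isotopy of attaching spheres extends to a contact isotopy supported in $O$, along which the twin can be transported back.

\begin{lemma}\label{lem:TwinCrit}
A handle $a$ of index $n$ attached in $O$ has a twin attached in $O$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:Std} we may suppose that $\phi=-|x|^2+2|y|^2$ near the critical point, so that $Z=-x\partial_x+2y\partial_y$. The flow identifies a neighbourhood of the attaching sphere with a neighbourhood of $\{y=0\}$ in a transversal $\{|x|=\varepsilon\}$. There
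$$\lambda=-2\,(d(x\cdot y)+y\cdot dx),$$
so this is the standard contact manifold $J^1S^{n-1}$. The spheres $\Lambda_c=\{(\varepsilon u,cu):u\in S^{n-1}\}$ are Legendrian, and are the Reeb translates of the attaching sphere $\Lambda_0$. Let $b$ be the transport of $a$ under the translation taking $\Lambda_0$ to $\Lambda_{c_0}$, for a small $c_0>0$. Its $\theta$-structure will be chosen below.

For $0<c<c_0$ the sphere $\Lambda_c$ misses both attaching spheres, so flows to a Legendrian sphere in $Y_{ab}$. In the chart of $a$ it flows to $\{(\sqrt{\varepsilon c}\,u,\varepsilon u)\}$. So as $c\to0$ these spheres tend to the belt sphere of $a$, smoothly in $\sqrt c$. Likewise, as $c\to c_0$ they tend to the belt sphere of $b$, parametrised by $-u$. The sign is absorbed by the symmetry $-1$ of the chart. Hence the two parametrised belt spheres are Legendrian isotopic in $Y_{ab}$.

A contact germ along a Legendrian sphere is determined up to isotopy by its restriction to the sphere. So we may transport $d_a$, upside down, along a contact isotopy of $Y_{ab}$ until it has the same $\ker\lambda$ as $d_b$ and agrees with it near the critical point. By Lemma \ref{lem:J} we get a homotopy $D_\tau$ from $d_a$ to $d_b$ through pseudoconvex cobordisms with fixed target $Y_{ab}$. If it is a homotopy of $\theta$-cobordisms, then $d_a^*$ and $d_b^*$ have the same kernel.

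To arrange this, let $W^+$ be obtained from the cobordism $h_{ab}:Y\to Y_{ab}$ by gluing on $\bigcup_\tau D_\tau$ along $D_0=d_a$, $D_1=d_b$ and the outgoing boundaries. It carries a complex vector bundle, and we need a $\theta$-structure on this which extends the given one on $Y$ and the core of $a$. Up to homotopy, $W^+$ is $h_{ab}$ with one $(n+1)$-cell, swept out by the unstable discs of the $D_\tau$. The attaching sphere of this cell consists of the unstable discs of $a$ and $b$ and the trace of the Legendrian isotopy. In each of the two charts, slide it across the quadrant $\{(\sigma u,\pm\sigma'u):\sigma,\sigma'\geq0\}$. It becomes the union of the two cores and the $\Lambda_c$ with $0\leq c\leq c_0$. So the cell cancels the core of $b$. The inclusion into $W^+$ of $Y$ together with the core of $a$ is therefore a homotopy equivalence, and the $\theta$-structure extends.
\end{proof}

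\begin{lemma}\label{lem:TwinSub}
Let $j<n$, and suppose that all handles of index $j+1$ induce isomorphisms on $M$. Then a handle $a$ of index $j$ attached in $O$ has a twin attached in $O$.
\end{lemma}
\begin{proof}
Choose three functions $p_0,p,p_1:\bR\to[0,\infty)$, equal to $w^2$ outside a compact set, as follows. Let $p_0(w)=w^2$. Let $p_1$ have a single critical point, a nondegenerate minimum at $1$ with value $0$. Let $p$ have nondegenerate minima at $0$ and $1$ with value $0$, a nondegenerate maximum between them, and no other critical point.

Put $a$ in the form of Lemma \ref{lem:Std} with $C$ large, and write $w=x_{j+1}$. For a convex combination $P$ of the three functions, set
$$\phi_P=\phi+\varepsilon^2\chi\cdot\big(P(w/\varepsilon)-(w/\varepsilon)^2\big),$$
where $\chi$ is a cut-off function of small support equal to $1$ near the critical point. The gradient of the added term is $O(\varepsilon)$, and its Hessian is $\chi\,(P''-2)\,dw^2+O(\varepsilon)$. So for small $\varepsilon$ the pair $(J,\phi_P)$ is pseudoconvex, and its critical points correspond to those of $P$.

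For $P=p$ we obtain two handles $a'$ and $b$ of index $j$, followed by a handle $c$ of index $j+1$. Along the linear path from $p$ to $p_0$, the critical point of $a'$ stays nondegenerate and lowest, hence free. At the end it is the only critical point. By Lemma \ref{lem:Cut}, $a'$ is homotopic to $a$ and $d_{a'}\cup c$ is homotopic to a cylinder. The path from $p$ to $p_1$ shows in the same way that $d_b\cup c$ is homotopic to a cylinder. As $c^*$ is an isomorphism, so are $d_{a'}^*$ and $d_b^*$. Thus $a'$ and $b$ are twins.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Stab}}

Suppose inductively that all morphisms induce isomorphisms on $H_q(F(-))$ for $q<k$. Consider the homology spectral sequence of the homotopy colimit in Proposition \ref{prop:Res}. For $q<k$ the diagram $S\mapsto H_q(F(Y_S))$ is constant, and the indexing poset is contractible, so $E^2_{p,q}=0$ for $p>0$. Therefore
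\begin{equation}\label{eq:Colim}
\colim_SM(Y_S)\overset{\sim}\lra M(Y).
\end{equation}

\emph{Surjectivity.} Let $a$ be a handle on $Y$. Its attaching sphere can be displaced by arbitrarily small contact isotopies. So we can choose handles $a_0=a,a_1,\ldots$, all homotopic to $a$, attached in pairwise disjoint open sets. The groups $M(Y_{a_s})$ generate the colimit in \eqref{eq:Colim}, and all have the same image in $M(Y)$. Hence $M(Y_a)\to M(Y)$ is surjective. It follows that every morphism induces a surjection on $M$.

\emph{Injectivity.} We argue by downward induction on the index of $a$. By Lemma \ref{lem:TwinCrit} or \ref{lem:TwinSub} we can choose $a_0=a,a_1,\ldots$ so that $a_{s+1}$ is a twin of $a_s$. We can also arrange that they are attached in pairwise disjoint open sets. To do so, attach $a_s$ and $a_{s+1}$ in an open set $O'_s$, choose a neighbourhood $O'_{s+1}$ of the attaching sphere of $a_{s+1}$ whose closure lies in $O'_s$ and misses that of $a_s$, and put $O_s=O'_s\setminus\overline{O'_{s+1}}$.

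Write $[m]=\{0,\ldots,m\}$. Since all maps in the diagram are surjective,
$$\colim_{S\subset[m]}M(Y_S)=M(Y_{[m]})\Big/\sum_{s=0}^m\ker\big(M(Y_{[m]})\to M(Y_{a_s})\big).$$
The maps for $s$ and $s+1$ both factor through $M(Y_{a_sa_{s+1}})$, so they have the same kernel. Thus all the kernels agree, and the colimit is $M(Y_a)$. Letting $m\to\infty$, we see from \eqref{eq:Colim} that $M(Y_a)\to M(Y)$ is an isomorphism. \qed

\subsection{Proof of Theorem \ref{thm:A}}

Universal sequences exist by Corollary \ref{cor:Univ}. By Theorems \ref{thm:Stab}, \ref{thm:GC} and \ref{thm:Cob}, the Pontrjagin--Thom map
$$\hocolim_{i\to\infty}\cC(\emptyset,\partial W_i)=F(\emptyset)\lra\Omega B\cC\simeq\Omega^\infty MT\theta$$
is a homology equivalence. The path component of the source containing the $W_i$ is $\hocolim_i\cM^\theta(W_i)$. \qed

\section{Proof of Theorem \ref{thm:B}: Comparison to complete intersections}\label{sec:CI}

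\subsection{From Weinstein families to symplectic bundles}

Let $U$ be a symplectic $\theta_n$-manifold which is the interior of a compact manifold built from handles of index $\leq n$. Examples are $V$ and the completion $\widehat W$ of a Weinstein $\theta_n$-domain. The fibre of $\theta_n$ has no homotopy in degrees $\geq n$, while relative to infinity $U$ has cells only of dimensions $\geq n$. So the space of $\theta_n$-structures agreeing with the given one at infinity is contractible. There is therefore a Pontrjagin--Thom map
$$B\Symp_c(U)\lra\Omega^\infty_0MT\theta_n.$$
It is compatible with extension by the identity along symplectic embeddings which preserve the $\theta_n$-structure.

A family in $\cM^{\theta_n}(W)$ has a fibrewise completion, whose end is canonically the symplectisation of $\partial W$. By Moser's argument this is a bundle with structure group $\Symp_c(\widehat W)$. Thus $\alpha$ factors through $B\Symp_c(\widehat W)$.

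The groups $H_*(\Omega^\infty_0MT\theta_n;\bZ)$ are finitely generated in each degree. So in degrees $\leq k$ the inverse of the isomorphism in Theorem \ref{thm:A} factors through a finite complex mapping to $\cM^{\theta_n}(W)$, for some $W=W_i$. The resulting bundle has its structure group supported in a compact piece $W'\subset\widehat W$, bounded by a level of the symplectisation. Hence
\begin{equation}\label{eq:Split}
H_*(B\Symp_c(\mathrm{int}\,W');\bZ)\lra H_*(\Omega^\infty_0MT\theta_n;\bZ)
\end{equation}
is split surjective in degrees $\leq k$.

\subsection{Embedding into a complete intersection}

\begin{lemma}\label{lem:Embed}
Let $r>n/2$. If the degrees of $X$ are all large enough then, after scaling its symplectic form, $W'$ embeds symplectically in $V$, preserving the $\theta_n$-structure up to homotopy.
\end{lemma}
\begin{proof}
By Eliashberg's theorem \cite[Theorem 1.1]{CE}, the Weinstein structure on $\widehat W$ is homotopic to that of a Stein manifold $(S,\phi)$ with $\phi\geq0$. So $W'$ embeds symplectically in a sublevel set $S_0$ of $\phi$. By the theorem of Eliashberg--Gromov and Sch\"urmann, $S$ is a closed complex submanifold of $\bC^{n+r}$, since $n+r\geq\lfloor 3n/2\rfloor+1$. For this, and for the theorems of Grauert and Cartan used below, see \cite{For}.

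As $S$ has the homotopy type of an $n$-complex, its $\theta_n$-structure is induced by a framing. Its normal bundle is stably trivial of rank $r>n/2$, so is trivial, and has a trivialisation which induces the stable class of this framing. By Grauert's Oka principle we may take the trivialisation to be holomorphic. By Cartan's Theorem B it is given by the differentials of entire functions $f_1,\ldots,f_r$ vanishing on $S$.

Let $\psi=\log(1+|z|^2)$ be the Fubini--Study potential. Choose $a>\max_{S_0}\psi$ and a regular value $R>a$ of $\psi|_S$, and put $S_1=S\cap\{\psi\leq R\}$. For small $\varepsilon$, a regularised maximum of $\psi$ and $a+\varepsilon\phi$ is strictly plurisubharmonic, equals $a+\varepsilon\phi$ near $S_0$, and equals $\psi$ near $\partial S_1$. By Moser's argument $S_0$, with its form scaled by $\varepsilon$, embeds symplectically in the interior of $S_1$ with the Fubini--Study form.

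Approximate the $f_i$ on a large ball by generic polynomials of any sufficiently large degrees. These define a smooth complete intersection transverse to the hyperplane at infinity. Its affine part contains a domain $C^\infty$-close to $S_1$, with nearly the same normal framing. By Moser's argument again, $S_0$ embeds there. Finally, all pairs $(X,V)$ of the same multidegree lie in one connected family, so are symplectomorphic compatibly with their framings.
\end{proof}

The map \eqref{eq:Split} therefore factors through $H_*(B\Symp_c(V);\bZ)$, which proves Theorem \ref{thm:B} (i). In particular $\bQ[\kappa_c]$ injects into $H^*(B\Symp_c(V);\bQ)$ in degrees $\leq k$. Extension by the identity gives a map $B\Symp_c(V)\to B\Symp(X)$. It preserves the $\kappa_c$ of positive degree, because the part of the bundle that is added is trivial. This proves (ii). \qed

\begin{remark}\label{rem:Alg}
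Let $\mathcal U$ be the space of $r$-tuples of forms of degrees $d_1,\ldots,d_r$ which define a smooth complete intersection. The universal family is the zero locus in $\mathcal U\times\mathbb{CP}^{n+r}$ of a section of $\bigoplus_i\mathcal O(d_i)$. Its vertical Chern classes are multiples of powers of the hyperplane class $x$, and for $m>n$
$$\pi_!(x^m)=d_1\cdots d_r\int_{\mathbb{CP}^{n+r}}x^{m+r}=0.$$
So every $\kappa_c$ in Theorem \ref{thm:B} vanishes when pulled back along the monodromy map $\mathcal U\to B\Symp(X)$.
\end{remark}

\begin{thebibliography}{GMTW}

\bibitem[Aya]{Aya} D.~Ayala, \emph{Geometric cobordism categories}, arXiv:0811.2280.

\bibitem[BEM]{BEM} M.~S.~Borman, Y.~Eliashberg, and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem[CMP]{CMP} R.~Casals, E.~Murphy, and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019).

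\bibitem[Cie]{Cie} K.~Cieliebak, \emph{A note on gradient-like vector fields}, arXiv:2406.02985.

\bibitem[CE]{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem[Ebe]{Eb} J.~Ebert, \emph{Algebraic independence of generalized MMM-classes}, Algebr. Geom. Topol. 11 (2011).

\bibitem[ERW]{ERW} J.~Ebert and O.~Randal-Williams, \emph{Semisimplicial spaces}, Algebr. Geom. Topol. 19 (2019).

\bibitem[EM]{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, AMS, 2002.

\bibitem[For]{For} F.~Forstneri\v{c}, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem[GMTW]{GMTW} S.~Galatius, I.~Madsen, U.~Tillmann, and M.~Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. 202 (2009).

\bibitem[GRW1]{GRW1} S.~Galatius and O.~Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. 212 (2014).

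\bibitem[GRW2]{GRW2} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds.~II}, Ann. of Math. 186 (2017).

\bibitem[Kup]{Kup} A.~Kupers, \emph{Three applications of delooping to $h$-principles}, Geom. Dedicata 202 (2019).

\bibitem[Laz]{Laz} O.~Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020); arXiv:1810.11728.

\bibitem[MW]{MW} I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem[Mur]{Mur} E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

\bibitem[Ozb]{Oz} B.~Ozbagci, \emph{A note on contact surgery diagrams}, Internat. J. Math. 16 (2005).

\bibitem[RW]{RW} O.~Randal-Williams, \emph{Monodromy and mapping class groups of 3-dimensional hypersurfaces}, arXiv preprint, 2023.

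\bibitem[Tou]{Tou} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\end{thebibliography}

\end{document}
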